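\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ot}{\otimes}
\newcommand{\tr}{{\rm tr}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\OUMD}{{\rm OUMD}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\pf}{\noindent{\it Proof.~~}}
\newcommand{\cqd}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{The UMD property for homogeneous Hilbertian operator spaces\\ and a problem of Ruan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the column Hilbert space $C$ fails the operator space UMD
property $\OUMD_p$ for every $1<p<\infty$. This answers a question of
Ruan. More generally, a Haagerup tensor product
$C_{p_1}\ot_h\cdots\ot_hC_{p_n}$ of column $p$-spaces is a UMD Banach
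space if and only if
$$\sum_{k=1}^{n-1}\Big|\frac1{p_k}-\frac1{p_{k+1}}\Big|<1 .$$
This solves a problem of Qiu and gives the exact range of exponents for
which the Schatten class $S_q$ is $\OUMD_p$. We deduce that a
homogeneous quotient of a subspace of $C\oplus R$ is $\OUMD_p$ precisely
when it is regular in the sense of Junge and Xu. The proof combines
Ramsey's theorem with a moment computation for products of free
$2\times2$ matrices.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A Banach space $X$ is UMD if martingale differences are unconditional in
$L_2(X)$. By the work of Burkholder, McConnell and Bourgain
\cite{burk,bourg}, this happens exactly when the Hilbert transform is
bounded on $L_2(\mathbb T;X)$. Hilbert spaces are the first examples.
The property passes from $X$ to $L_p(X)$ for $1<p<\infty$, so all
iterated spaces $L_p(L_q)$ with $1<p,q<\infty$ have it.

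Pisier \cite{pis-ast} introduced the corresponding notion for operator
spaces. An operator space $E$ is $\OUMD_p$ if transforms by signs of
noncommutative martingales are uniformly bounded on $L_p(\mathcal M;E)$,
for $\mathcal M$ hyperfinite. Applied to classical martingales with
matrix values, the definition shows that $S_p[E]$ is then a UMD Banach
space. Pisier and Xu \cite{px} proved that $S_p$ is $\OUMD_p$. Musat
\cite{musat} deduced by interpolation that the column subspace $C_q$ of
$S_q$ is $\OUMD_p$ for all $1<p,q<\infty$. This covers the operator
Hilbert space $OH=C_2$. It leaves out the two basic Hilbertian operator
spaces, the column space $C=C_\infty$ and the row space $R=C_1$. Ruan
asked whether $C$ is $\OUMD_p$ for some or all $p$ (see
\cite[Question~1.1]{qiu}). The answer is negative.

\begin{thm}\label{ruan}
For every $1<p<\infty$ the Banach spaces $S_p[C]$ and $S_p[R]$ fail to
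be UMD. Hence neither $C$ nor $R$ is $\OUMD_p$.
\end{thm}

The closest earlier work is that of Qiu \cite{qiu}. He showed that
$S_p[C]$ is superreflexive and embeds isometrically into $S_u[S_v]$ for
some $1<u,v<\infty$. All these spaces are Haagerup tensor products of
column spaces, and he asked whether $C_{p_1}\ot_h\cdots\ot_hC_{p_n}$ is
always UMD when $1<p_k<\infty$. He also proved that the UMD constants
can tend to infinity with $n$. Our main result decides the question for
every choice of exponents.

\begin{thm}\label{main}
Let $1\le p_1,\dots,p_n\le\infty$. The Banach space
$C_{p_1}\ot_h\cdots\ot_hC_{p_n}$ is UMD if and only if
\begin{equation}\label{crit}
\sum_{k=1}^{n-1}\Big|\frac1{p_k}-\frac1{p_{k+1}}\Big|<1 .
\end{equation}
\end{thm}

Sufficiency follows from interpolation arguments of the kind used in
\cite{musat,qiu}. The new part is necessity. For $S_p[C]$ the sum in
\eqref{crit} is exactly $1$, so Ruan's problem is a boundary case. Below
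$p'$ denotes the exponent conjugate to $p$.

\begin{cor}\label{schatten}
Let $1<p,q<\infty$. Then $S_q$ is $\OUMD_p$ if and only if $S_p[S_q]$ is
UMD, if and only if
\begin{equation}\label{range}
\Big|\frac1p-\frac1q\Big|<\min\Big(\frac1q,\frac1{q'}\Big).
\end{equation}
\end{cor}

For instance, $S_2[S_4]$ is not UMD. It was stated in \cite{musat} that
$S_q$ is $\OUMD_p$ for all $1<p,q<\infty$. As reported in \cite{qiu},
Parcet found a gap in the argument, and the part unaffected by it is the
range \eqref{range}. The corollary shows that this range is optimal.

\medskip

Our last result concerns the class $HQS(C\oplus R)$ of infinite
dimensional separable homogeneous quotients of subspaces of $C\oplus R$.
Junge and Xu \cite{jx} attach to such a space $F$, with orthonormal
basis $(e_k)$, the fundamental functions
$$\Phi_c(n)=\Big\|\sum_{k\le n}e_{k1}\ot e_k\Big\|^2_{C\ot_{\min}F},\qquad
\Phi_r(n)=\Big\|\sum_{k\le n}e_{1k}\ot e_k\Big\|^2_{R\ot_{\min}F}.$$
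They call $F$ \emph{regular} if there are $c,\varepsilon>0$ such that
both functions satisfy
$$c^{-1}(n/k)^{\varepsilon}\le\Phi(n)/\Phi(k)\le c\,(n/k)^{1-\varepsilon},
\qquad n\ge k\ge1 .$$
This is the hypothesis of their classification theorem and of their
formulas for exactness and projection constants. It turns out to be
equivalent to the operator space UMD property.

\begin{thm}\label{reg}
For $F\in HQS(C\oplus R)$ the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $F$ is $\OUMD_p$ for every $1<p<\infty$;
\item $S_p[F]$ is UMD for some $1<p<\infty$;
\item $F$ is regular;
\item $F$ is completely isomorphic to a quotient of a subspace of
$C_q\oplus R_q$ for some $1<q<\infty$.
\end{enumerate}
\end{thm}

Let us describe the proof of Theorem~\ref{main}. We construct a large
matrix $W(z)$, depending on $z\in\mathbb T$, whose entries are monomials
in $z$. It has two properties. First, its singular values become more
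concentrated as $z$ moves away from $1$. Second, its rows and columns
can be placed on a line so that most exponents of $z$ can be read from
the order of the line. With $W$ we associate a tensor $x_f$ to each
function $f$ on $\mathbb T$. By the first property, the norm of $x_f$ is
controlled by a weighted norm of $f$, with a weight that is small near
$z=1$. By the second, a difference of two triangular truncations
replaces $f$ by its mean. The mean is unbounded for this weight as soon
as \eqref{crit} fails. The first property comes from freeness and the
second from Ramsey's theorem.

Section~1 lists the facts we use. The matrices $W(z)$ are built in
section~2, and Theorems~\ref{main} and \ref{ruan} are proved in
section~3. Section~4 contains the proof of Theorem~\ref{reg}.
Corollary~\ref{schatten} and further examples are in section~5.

\section{Preliminaries}

For a Hilbert space $H$ and $0\le\theta\le1$ let $H_\theta=(H^c,H^r)_\theta$
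be the complex interpolation space between the column and row
structures. Thus $C_p=(\ell_2)_{1/p}$ and $R_p=C_{p'}$. Given finite
dimensional Hilbert spaces $H^1,\dots,H^n$ and
$\theta=(\theta_1,\dots,\theta_n)\in[0,1]^n$, put
$$X_\theta=H^1_{\theta_1}\ot_h\cdots\ot_hH^n_{\theta_n}.$$
We use the following standard facts; see
\cite{pis-oh,pis-ast,pis-intro} and \cite[sections~2 and 3]{qiu}.

\begin{enumerate}[(P1)]
\item A bounded map $H_\theta\to K_\theta$ is completely bounded with
the same norm. The matrix norms of $H_\theta$ are obtained by
interpolating the column norm $\|\sum x_v^*x_v\|^{1/2}$ and the row norm
$\|\sum x_vx_v^*\|^{1/2}$ of $\sum x_v\ot e_v$.

\item $H_\theta\ot_hK_\theta=(H\ot_2K)_\theta$ completely isometrically.
As a Banach space, $H_\theta\ot_hK_{\theta'}$ is the Schatten class
$S_q$ with $2/q=1+\theta-\theta'$.

\item $(X_\theta,X_{\theta'})_\eta=X_{(1-\eta)\theta+\eta\theta'}$
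(Kouba's theorem). The dual of $X_\theta$ is $X_{1-\theta}$, and
$|\langle x,y\rangle|\le\|x\|_{X_\theta}\|y\|_{X_{1-\theta}}$ for the
Hilbert space inner product.

\item If $y_k$ are matrices over $H^k_{\theta_k}$ of compatible sizes,
$y_1$ a row and $y_n$ a column, then their matrix product satisfies
$\|y_1\odot\cdots\odot y_n\|_{X_\theta}\le\prod_k\|y_k\|$.

\item $S_p[E]=C_p\ot_hE\ot_hR_p$ and $S_p[S_p[E]]=S_p[E]$. The functor
$S_p[\,\cdot\,]$ respects subspaces and quotients, and it respects
$E\oplus F$ up to universal constants.
\end{enumerate}

Call $\theta$ \emph{admissible} if the UMD constant of $X_\theta$ is
bounded independently of $H^1,\dots,H^n$. For $\theta_k=1/p_k$ this
means that $C_{p_1}\ot_h\cdots\ot_hC_{p_n}$ is UMD. By (P3), the set of
admissible vectors is convex and invariant under $\theta\mapsto1-\theta$.
By (P2), it contains the constant vectors. The next observation is
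essentially in \cite{qiu}.

\begin{lem}\label{shift}
The Banach space $X_\theta$ depends only on the differences
$\delta_k=\theta_k-\theta_{k+1}$.
\end{lem}

\pf Let $\theta$ and $\theta+c\mathbf 1$ lie in $[0,1]^n$, with $0<c<1$
(the case $c=1$ is in (P2)). Put $\theta'=\theta/(1-c)\in[0,1]^n$. Then
$X_\theta=(X_{\theta'},X_{\mathbf 0})_c$ and
$X_{\theta+c\mathbf 1}=(X_{\theta'},X_{\mathbf 1})_c$. Both
$X_{\mathbf 0}$ and $X_{\mathbf 1}$ carry the Hilbert tensor norm. \cqd

Let $(e_i)$ and $(e_j)$ be orthonormal bases of $H^1$ and $H^n$. Attach
an integer $a_i$ to each $i$ and an interval of integers $I_j=[l_j,r_j]$
to each $j$. The associated \emph{band projection} on $X_\theta$ fixes
$e_i\ot h\ot e_j$ if $a_i\in I_j$ and annihilates it otherwise.

\begin{lem}\label{band}
If $\theta$ is admissible, the band projections on the spaces $X_\theta$
are uniformly bounded.
\end{lem}

\pf For integers $b_j$ and $\zeta\in\mathbb T$ define
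$U_\zeta(e_i\ot h\ot e_j)=\zeta^{a_i-b_j}\,e_i\ot h\ot e_j$. By (P1) this
is an isometry of $X_\theta$. The Riesz projection sends the function
$\zeta\mapsto U_\zeta x$ to $\zeta\mapsto U_\zeta T_bx$, where $T_b$
keeps the coordinates with $a_i\ge b_j$. So $\|T_b\|$ is at most the
norm of the Riesz projection on $L_2(\mathbb T;X_\theta)$, which is
controlled by the UMD constant. A band projection is $T_l-T_{r+1}$. \cqd

\section{Matrices adapted to a linear order}

For an integer $d\ge1$ and $|z|=1$ put
$$\Lambda(z)=1+\frac d4\,|1-z|^2 .$$
For intervals, $I<I'$ means that $I$ lies strictly to the left of $I'$.
This section is devoted to the following construction.

\begin{prop}\label{circuit}
Let $d,L\ge1$. There exist a finite set $V$, a matrix
$$W(z)=\big(c_{vw}\,z^{N_{vw}}\big)_{v,w\in V},\qquad
c_{vw}\in\mathbb R,\quad N_{vw}\in\{0,\dots,d\},$$
and for each $v\in V$ nonempty intervals of integers
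$I_1(v)<\cdots<I_L(v)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item For $|z|=1$ and $k=1,2,3$, all diagonal entries of $|W(z)|^{2k}$
and of $|W(z)^*|^{2k}$ are equal to one number $\mu_k(z)$, and
\begin{equation}\label{mom}
\mu_1(z)=1,\qquad\mu_2(z)=\Lambda(z),\qquad\mu_3(z)\le\tfrac32\Lambda(z)^2 .
\end{equation}
\item Call $(v,w)$ \emph{good} if $I_i(v)\subset I_{i+N_{vw}}(w)$ for
all $1\le i\le L-N_{vw}$. The sum of $c_{vw}^2$ over the pairs that are
not good is at most $|V|/L$.
\end{enumerate}
\end{prop}

We need two lemmas. The first is a known consequence of Ramsey's
theorem. It is a finite form of the extreme amenability of the group of
order automorphisms of $\mathbb Q$, due to Pestov \cite{pestov}. If
$\tau=(\tau_1<\cdots<\tau_m)$ and $S\subset\{1,\dots,m\}$, we write
$\tau_S$ for the corresponding subsequence.

\begin{lem}\label{ramsey}
Let $k\le m$ and $\eta>0$. There is a nonempty finite family
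$(\tau(g))_{g\in G}$ of increasing $m$-tuples of integers with the
following property. For any two $k$-element subsets $S,S'$ of
$\{1,\dots,m\}$ there is a permutation $\pi$ of $G$ such that
$\tau_S(g)=\tau_{S'}(\pi g)$ for all but at most $\eta|G|$ elements $g$.
\end{lem}

\pf Consider probability measures $\nu$ on the increasing $m$-tuples in
$\{1,\dots,n_0\}$, and let $\nu_S$ be the law of $\tau_S$. By the
minimax theorem,
$$\min_\nu\sum_{S,S'}\|\nu_S-\nu_{S'}\|_1
=\max_\phi\min_\tau\sum_{S,S'}\big(\phi_{S,S'}(\tau_S)-\phi_{S,S'}(\tau_{S'})\big),$$
where the $\phi_{S,S'}$ are functions from the $k$-subsets of
$\{1,\dots,n_0\}$ to $[-1,1]$. Divide $[-1,1]$ into finitely many
intervals of length at most $\frac\eta2\binom mk^{-2}$. Colour each
$k$-subset by the list of the intervals that contain the values of the
$\phi_{S,S'}$ on it. The number of colours depends on neither $\phi$ nor
$n_0$. For large $n_0$, Ramsey's theorem gives an $m$-tuple all of whose
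$k$-subsets have the same colour. So the right side is at most $\eta/2$.

Hence some $\nu$ with rational weights satisfies
$\|\nu_S-\nu_{S'}\|_1\le\eta$ for all $S,S'$. Write $\nu$ as the
empirical law of a finite family, and define $\pi$ by matching equal
values of $\tau_S$ and $\tau_{S'}$ as far as possible. \cqd

The second lemma is an instance of the additivity of the variance under
products of free variables of mean one, familiar from Voiculescu's free
probability. Let
$$\Gamma(z)=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-z\end{pmatrix},
\qquad\text{that is,}\quad\Gamma(z)_{ab}=\frac{(-z)^{ab}}{\sqrt2}
\quad(a,b\in\{0,1\}).$$
Let $\mathcal A$ be the group algebra of the free group with generators
$\lambda_{l,b}$ ($1\le l\le d$, $b\in\{0,1\}$), and let $\varphi$ be its
canonical trace. Put $U_l=\diag(\lambda_{l,0},\lambda_{l,1})$ and
$$\mathcal W=\Gamma(z)U_1\,\Gamma(z)U_2\cdots\Gamma(z)U_d\in M_2(\mathcal A).$$

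\begin{lem}\label{free}
For $k=1,2,3$, the diagonal entries of $(\mathcal W\mathcal W^*)^k$ and
of $(\mathcal W^*\mathcal W)^k$ all have the same trace $\mu_k(z)$, and
\eqref{mom} holds.
\end{lem}

\pf Write $\Gamma=\Gamma(z)$, and let $J$ be the matrix exchanging the
two coordinates. Then $J\Gamma J=D\Gamma D'$ with $D=\diag(1,-\bar z)$
and $D'=\diag(-z,1)$. Therefore
$J\mathcal WJ=D\,\kappa(\mathcal W)\,D^{-1}$, where $\kappa$ is the
trace preserving $*$-automorphism of $\mathcal A$ given by
$\lambda_{l,0}\mapsto-z\lambda_{l,1}$ and
$\lambda_{l,1}\mapsto-\bar z\lambda_{l,0}$. It follows that the two
diagonal entries of any product of $\mathcal W$ and $\mathcal W^*$ have
the same trace. So the four numbers in question are equal to
$\mu_k^{(d)}=\tr(\mathcal W\mathcal W^*)^k$, where $\tr$ is the
normalized trace of $M_2(\mathcal A)$.

We compute them by induction on $d$, starting from $\mu_k^{(0)}=1$.
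Write $\mathcal W=\Gamma U_1\mathcal W'$ and $P=\mathcal W'\mathcal W'^*$.
By induction $\varphi(P_{00})=\varphi(P_{11})=1$. We have
$$U_1^*\Gamma^*\Gamma U_1=1+S,\qquad
S=\begin{pmatrix}0&\gamma w\\\bar\gamma w^*&0\end{pmatrix},\qquad
\gamma=\frac{1-z}2,\quad w=\lambda_{1,0}^{-1}\lambda_{1,1}.$$
Thus $\mu^{(d)}_k=\tr(P+PS)^k$. The entries of $P$ involve only the
generators with $l\ge2$. Hence every term containing an odd number of
factors $S$ has trace zero. If $Y$ is a power of $P$, freeness gives
$$\tr(YSPS)=\frac{|\gamma|^2}2\big(\varphi(Y_{00})\varphi(P_{11})
+\varphi(Y_{11})\varphi(P_{00})\big)=|\gamma|^2\,\tr\,Y .$$
Consequently
$$\mu_1^{(d)}=1,\qquad\mu_2^{(d)}=\mu_2^{(d-1)}+|\gamma|^2,\qquad
\mu_3^{(d)}=\mu_3^{(d-1)}+3|\gamma|^2\mu_2^{(d-1)} .$$
So $\mu_2^{(d)}=\Lambda$ and
$\mu_3^{(d)}\le1+3d|\gamma|^2+\frac32d^2|\gamma|^4\le\frac32\Lambda^2$.
\cqd

\noindent{\it Proof of Proposition~\ref{circuit}.}
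Apply Lemma~\ref{ramsey} with $k=2L$, $m=4L+3$ and $\eta=1/(dL)$. For
$g\in G$, $a,b\in\{0,1\}$ and $1\le i\le L$ define
$$I_i(g,a)=\big[\tau_{4i+2a}(g),\,\tau_{4i+2a+1}(g)\big],\qquad
O_i(g,b)=\big[\tau_{4i-2b}(g),\,\tau_{4i-2b+3}(g)\big].$$
Inspecting the four values of $(a,b)$ gives
\begin{equation}\label{nest}
I_i(g,a)\subset O_{i+ab}(g,b)\qquad\text{whenever }i+ab\le L .
\end{equation}
The endpoints of each of the four systems $(I_i(g,a))_i$ and
$(O_i(g,b))_i$ form a subsequence of $\tau(g)$ of length $2L$. So there
are permutations $\pi_0,\pi_1$ of $G$ such that, for each $b$,
\begin{equation}\label{match}
O_i(g,b)=I_i(\pi_bg,b)\qquad(1\le i\le L)
\end{equation}
for all but a proportion $\eta$ of the elements $g$.

Free groups are residually finite. Choose a finite group $Q$ with
elements $\sigma_{l,b}$ ($1\le l\le d$, $b\in\{0,1\}$) that satisfy no
nontrivial reduced relation of length at most $6d$. Replace $G$ by
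$G\times Q$, letting the intervals depend only on the first coordinate.
Put $\pi_{l,b}(g,\sigma)=(\pi_bg,\sigma\sigma_{l,b})$. Then \eqref{nest}
still holds, and \eqref{match} holds with $\pi_{l,b}$ in place of
$\pi_b$ outside a proportion $\eta$. Moreover, no nontrivial reduced
word of length at most $6d$ in the $\pi_{l,b}$ has a fixed point.

Let $V=G\times\{0,1\}$, with the intervals $I_i(g,a)$. Let $W(z)$ be
obtained from $\mathcal W$ by replacing $\lambda_{l,b}$ with the
permutation matrix whose nonzero entries are at the positions
$(g,\pi_{l,b}g)$. For a word of length at most $6d$ in these matrices
and their inverses, every diagonal entry equals the value of $\varphi$
on the same word in the $\lambda_{l,b}$. So (i) follows from
Lemma~\ref{free}.

The entries of $W(z)$ are sums over paths. A path is determined by a
starting point $v_0=(g_0,a_0)$ and bits $a_1,\dots,a_d$, through
$v_l=(g_l,a_l)$ and $g_l=\pi_{l,a_l}g_{l-1}$. It contributes
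$$2^{-d/2}(-z)^N,\qquad N=\sum_{l=1}^da_{l-1}a_l,$$
to the entry $(v_0,v_d)$. Distinct paths from $v_0$ end at distinct
points, because there are no short words with fixed points. Hence $W(z)$
has the stated form; we put $N_{vw}=0$ when $c_{vw}=0$.

The numbers $c_{vw}^2/|V|$ form the law of $(v_0,v_d)$ for a uniformly
chosen path. At step $l$ the element $g_{l-1}$ is uniform and
independent of $a_l$. So with probability at least $1-d\eta=1-1/L$ we
have $O_i(g_{l-1},a_l)=I_i(v_l)$ for all $i$ and $l$. On this event
\eqref{nest} gives $I_i(v_{l-1})\subset I_{i+a_{l-1}a_l}(v_l)$ whenever
$i+a_{l-1}a_l\le L$. Composing these inclusions shows that $(v_0,v_d)$
is good. This proves (ii). \cqd

\section{Haagerup tensor products of column spaces}

For $\theta\in[0,1]^n$ let $\delta_k=\theta_k-\theta_{k+1}$ and
$$s=\sum_{\delta_k>0}\delta_k,\qquad t=\sum_{\delta_k<0}|\delta_k| .$$
Theorem~\ref{main} asserts that $\theta$ is admissible if and only if
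$s+t<1$. When $\theta\in(0,1)^n$ we also put
$$q_k=\frac2{1+\delta_k},\qquad
\rho=\frac{1+\theta_1-\theta_n}2=\frac{1+s-t}2 .$$

We begin with an upper estimate for certain tensors. Let $V$ and $Z$ be
finite sets. Let $(\xi_z)_{z\in Z}$ and $(\xi'_z)_{z\in Z}$ be
orthonormal systems in a finite dimensional Hilbert space $H$. Take
$H^1=H\ot\ell_2(V)$, $H^n=\ell_2(V)\ot H$ and $H^k=\ell_2(V)$ for
$1<k<n$. Given matrices $B_1(z),\dots,B_{n-1}(z)$ indexed by $V$, define
\begin{equation}\label{tensor}
x=\sum_{z\in Z}\ \sum_{\bv\in V^n}\ \prod_{k=1}^{n-1}B_k(z)_{v_kv_{k+1}}\;
(\xi_z\ot e_{v_1})\ot e_{v_2}\ot\cdots\ot e_{v_{n-1}}\ot(e_{v_n}\ot\xi'_z).
\end{equation}
For a matrix $B$, let $[B]_q^q$ be the largest diagonal entry of $|B|^q$
and $|B^*|^q$.

\begin{lem}\label{norm}
Let $\theta\in(0,1)^n$ and $\beta(z)=\prod_k[B_k(z)]_{q_k}$. Then
$$\|x\|_{X_\theta}\le\Big(|V|\sum_{z\in Z}\beta(z)^{1/\rho}\Big)^{\rho}.$$
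\end{lem}

\pf Discard the $z$ with $\beta(z)=0$. Normalize the matrices so that
$[B_k(z)]_{q_k}=1$, keeping the factor $\beta(z)$ in front of each term
of $x$. Write $B_k=U_k|B_k|$ with $U_k$ unitary. For
$0\le{\rm Re}\,\zeta\le1$ put
$$A_k(z,\zeta)=U_k(z)\,|B_k(z)|^{\zeta q_k/2},\qquad
D_k(z,\zeta)=|B_k(z)|^{(1-\zeta)q_k/2},$$
the powers being taken on the support. Since
$q_k(\theta_k+1-\theta_{k+1})=2$, we have
$B_k(z)=A_k(z,\theta_k)D_k(z,\theta_{k+1})$. The normalization gives
\begin{equation}\label{edges}
\begin{array}{lll}
\|A_k\|\le1,&(D_k^*D_k)_{vv}\le1&\text{if }{\rm Re}\,\zeta=0,\\[2pt]
\|D_k\|\le1,&(A_kA_k^*)_{vv}\le1&\text{if }{\rm Re}\,\zeta=1 .
\end{array}
\end{equation}
Define matrices over $H^1$, $H^k$ ($1<k<n$) and $H^n$, with bond space
$\ell_2(Z)\ot\ell_2(V)$, by
\begin{align*}
y_1(\zeta)&=\sum_{z,v}\beta(z)^{\zeta/2\rho}\,
\big[e_z^*\ot e_v^*A_1(z,\zeta)\big]\ot(\xi_z\ot e_v),\\
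y_k(\zeta)&=\sum_{z,v}\big[e_{zz}\ot D_{k-1}(z,\zeta)\,e_{vv}\,A_k(z,\zeta)\big]\ot e_v,\\
y_n(\zeta)&=\sum_{z,v}\beta(z)^{(1-\zeta)/2\rho}\,
\big[e_z\ot D_{n-1}(z,\zeta)e_v\big]\ot(e_v\ot\xi'_z).
\end{align*}
Then $x=y_1(\theta_1)\odot\cdots\odot y_n(\theta_n)$.

Let $1<k<n$. The squared column norm of $y_k(\zeta)$ is
$\max_z\|A_k^*\,\diag(D_{k-1}^*D_{k-1})\,A_k\|$, where $\diag$ denotes
the diagonal part. Its squared row norm is
$\max_z\|D_{k-1}\,\diag(A_kA_k^*)\,D_{k-1}^*\|$. By \eqref{edges}, the
first is at most $1$ on ${\rm Re}\,\zeta=0$ and the second is at most
$1$ on ${\rm Re}\,\zeta=1$. Hence $\|y_k(\theta_k)\|\le1$ by (P1).

Put $\Sigma=|V|\sum_z\beta(z)^{1/\rho}$. On ${\rm Re}\,\zeta=0$ the
squared column norm of $y_1(\zeta)$ is $\max_z\|A_1\|^2\le1$. On
${\rm Re}\,\zeta=1$ its squared row norm is
$\sum_{z,v}\beta(z)^{1/\rho}(A_1A_1^*)_{vv}\le\Sigma$. Thus
$\|y_1(\theta_1)\|\le\Sigma^{\theta_1/2}$. In the same way
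$\|y_n(\theta_n)\|\le\Sigma^{(1-\theta_n)/2}$. We conclude by (P4). \cqd

The next proposition treats the boundary case.

\begin{prop}\label{boundary}
Let $\theta\in(0,1)^n$ satisfy $s+t=1$ and $0<t\le1/2$. For every
$d\ge2$ there is a band projection $T$ on one of the spaces $X_\theta$
with $\|T\|\ge c_n(\log d)^t$, where $c_n>0$ depends only on $n$.
\end{prop}

\pf Here $\rho=s$. Let $L$ be a multiple of $4$ with
$L\ge128\,nd\,(3/2)^n$, and take $V$, $W(z)$ and the intervals from
Proposition~\ref{circuit}. Let $Z$ be the set of $L$-th roots of unity
and $H=\ell_2^L$. Put $\xi_z=L^{-1/2}(z^i)_{i=1}^L$ and
$\xi'_z=L^{-1/2}(z^{-j})_{j=1}^L$. Define
$$B_k(z)=W(z)\ \text{ if }\delta_k<0,\qquad B_k(z)=1\ \text{ otherwise}.$$
For a function $f$ on $Z$, let $x_f$ be the tensor \eqref{tensor} with
the term of index $z$ multiplied by $f(z)$. We shall use the constant
function $1$ and the function $f=\Lambda^{-1/2}$. The mean of the latter
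satisfies
\begin{equation}\label{mean}
\alpha=\frac1L\sum_{z\in Z}\Lambda(z)^{-1/2}
\ge\frac1L\sum_{j=0}^{L-1}\frac1{1+\pi\sqrt d\,j/L}
\ge\frac{\log(1+\pi\sqrt d)}{\pi\sqrt d}.
\end{equation}

By \eqref{mom} and H\"older's inequality for spectral measures, the
diagonal entries of $|W(z)|^{2r}$ and $|W(z)^*|^{2r}$ are at most
\begin{equation}\label{holder}
\Lambda(z)^{r-1}\ \text{ for }1\le r\le2,\qquad
\tfrac32\Lambda(z)^{r-1}\ \text{ for }2\le r\le3 .
\end{equation}

\medskip\noindent{\it Step 1: the norm of $x_f$.}
If $\delta_k<0$, then $|\delta_k|\le1/2$, so $2<q_k\le4$. By
\eqref{holder},
$[W(z)]_{q_k}\le\Lambda(z)^{1/2-1/q_k}=\Lambda(z)^{|\delta_k|/2}$.
Apply Lemma~\ref{norm}, absorbing $f(z)$ into $B_1(z)$. We have
$\beta(z)\le\Lambda(z)^{(t-1)/2}=\Lambda(z)^{-s/2}$, and therefore
\begin{equation}\label{input}
\|x_f\|_{X_\theta}\le(\alpha L|V|)^s .
\end{equation}

\medskip\noindent{\it Step 2: a test vector.}
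Let $Z'=\{z\in Z:{\rm Re}\,z\le0\}$. Then $|Z'|\ge L/2$, and
$\Lambda\ge d/2$ on $Z'$. Let $y$ be the tensor \eqref{tensor}, with the
sum restricted to $z\in Z'$, built from
$$B'_k(z)=\Lambda(z)^{-1}W(z)W(z)^*W(z)\ \text{ if }\delta_k<0,\qquad
B'_k(z)=1\ \text{ otherwise}.$$
The exponents attached to $1-\theta$ are the $q_k'$, and $\rho$ is
replaced by $1-s=t$. If $\delta_k<0$, then $|B'_k|=\Lambda^{-1}|W|^3$,
$|B_k'^*|=\Lambda^{-1}|W^*|^3$ and $2\le3q'_k/2<3$. So \eqref{holder}
gives
$$[B'_k(z)]_{q'_k}\le\tfrac32\Lambda(z)^{1/2-1/q'_k}
=\tfrac32\Lambda(z)^{-|\delta_k|/2}.$$
By Lemma~\ref{norm},
\begin{equation}\label{test}
\|y\|_{X_{1-\theta}}\le(3/2)^n\,(L|V|)^t\,(2/d)^{t/2}.
\end{equation}
By \eqref{mom}, for every $k$, $z$ and $v$,
$$\sum_wB_k(z)_{vw}\overline{B'_k(z)_{vw}}=1,\qquad
\sum_w|B'_k(z)_{vw}|^2\le\tfrac32 .$$
Summing successively over $v_n,\dots,v_1$, we obtain
\begin{equation}\label{pair}
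\langle x_1,y\rangle=|Z'||V|\ge\tfrac12L|V|,\qquad
\|y\|_2^2\le(3/2)^nL|V|,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert tensor norm.

\medskip\noindent{\it Step 3: the band projection.}
Attach to the basis vector $e_i\ot e_v$ of $H^1$ the left endpoint of
$I_i(v)$. Attach to the basis vector $e_w\ot e_j$ of $H^n$ the interval
$I_j(w)$. Let $T$ be the resulting band projection. We claim that
\begin{equation}\label{error}
\|Tx_f-\alpha x_1\|_2^2\le8nd\,\alpha^2|V| .
\end{equation}

Write $\prod_kB_k(z)_{v_kv_{k+1}}=c(\bv)z^{N(\bv)}$. Here $N(\bv)$ is
the sum of the $N_{v_kv_{k+1}}$ over the $k$ with $\delta_k<0$, so
$0\le N(\bv)\le nd$. The matrix $(c_{vw}^2)$ is doubly stochastic
because $\mu_1=1$. Hence $\sum_\bv c(\bv)^2=|V|$. Call $\bv$ good if
$c(\bv)\ne0$ and $(v_k,v_{k+1})$ is good whenever $\delta_k<0$. By
Proposition~\ref{circuit}(ii), the other $\bv$ contribute at most
$n|V|/L$ to this sum. For good $\bv$ we have $v_k=v_{k+1}$ whenever
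$\delta_k\ge0$, and so
\begin{equation}\label{chain}
I_i(v_1)\subset I_{i+N(\bv)}(v_n)\qquad(1\le i\le L-nd).
\end{equation}

The coordinates of $x_f$ are
$$x_f(i,\bv,j)=c(\bv)\,\frac1L\sum_{z\in Z}f(z)\,z^{\,i+N(\bv)-j}.$$
As $f\ge0$, their modulus is at most $\alpha|c(\bv)|$, and they equal
$\alpha c(\bv)$ when $j=i+N(\bv)$. The coordinate $x_1(i,\bv,j)$ equals
$c(\bv)$ if $j\equiv i+N(\bv)$ modulo $L$, and vanishes otherwise.

Fix $(i,\bv)$. The intervals $I_j(v_n)$ are disjoint, so $T$ keeps at
most one value of $j$. If $\bv$ is good and $i\le L-nd$, then by
\eqref{chain} it keeps $j=i+N(\bv)$. In that case $Tx_f$ and
$\alpha x_1$ agree at $(i,\bv,j)$ for all $j$. Any other pair $(i,\bv)$
contributes at most $4\alpha^2c(\bv)^2$ to the left side of
\eqref{error}. The sum of $c(\bv)^2$ over these other pairs is at most
$n|V|+nd|V|$. This proves \eqref{error}.

\medskip\noindent{\it Step 4: conclusion.}
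By \eqref{pair}, \eqref{error} and the choice of $L$,
$$|\langle Tx_f,y\rangle|\ge\alpha L|V|
\Big(\frac12-\Big(\frac{8nd\,(3/2)^n}L\Big)^{1/2}\Big)\ge\frac14\,\alpha L|V| .$$
Compare this with \eqref{input} and \eqref{test}. Since $s+t=1$, the
powers of $L|V|$ cancel and we get
$$\|T\|\ge\frac14\Big(\frac23\Big)^n\big(\alpha\sqrt{d/2}\,\big)^t .$$
Together with \eqref{mean}, this is the assertion. \cqd

\noindent{\it Proof of Theorem~\ref{main}.}
Suppose first that $\sigma=s+t<1$. The case $\sigma=0$ is Hilbertian, so
let $\sigma>0$. For $1\le k<n$ define $\theta^{(k)}\in[0,1]^n$ as
follows. If $\delta_k\ge0$, its first $k$ entries are $\sigma$ and the
others are $0$. If $\delta_k<0$, its first $k$ entries are $0$ and the
others are $\sigma$. By (P2), $X_{\theta^{(k)}}$ is a Schatten class
$S_q$ with $2/q=1\pm\sigma$. Since $S_q$ is UMD for $1<q<\infty$, the
vector $\theta^{(k)}$ is admissible. So is the convex combination
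$\sum_k\sigma^{-1}|\delta_k|\,\theta^{(k)}$, which has the same
differences as $\theta$. By Lemma~\ref{shift}, $\theta$ is admissible.

Now suppose that $\theta$ is admissible and $s+t\ge1$. Taking a convex
combination with a constant vector, we may assume $s+t=1$. We cannot
have $|\theta_j-\theta_k|=1$ for some $j,k$, since the spaces $X_\theta$
would then contain $S_1^m$ or $S_\infty^m$ for every $m$. Therefore
$\theta$ is not monotone, that is, $s,t>0$. By Lemma~\ref{shift} we may
also assume $\theta\in(0,1)^n$. Passing to $1-\theta$ exchanges $s$ and
$t$, so we may assume $t\le1/2$. Letting $d\to\infty$ in
Proposition~\ref{boundary} contradicts Lemma~\ref{band}. \cqd

\noindent{\it Proof of Theorem~\ref{ruan}.}
By (P5), $S_p[C]$ and $S_p[R]$ correspond to $\theta=(1/p,0,1/p')$ and
$\theta=(1/p,1,1/p')$. In both cases $s+t=1/p+1/p'=1$. \cqd

\section{Homogeneous spaces and the regularity condition}

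For $a>0$, $aE$ denotes $E$ with its matrix norms multiplied by $a$. In
an intersection, a term with coefficient $0$ is omitted. In this section
$\sim$ and $\lesssim$ hold up to constants independent of the variables.

Let $2\le q\le\infty$. Let $u=(u_j)$ and $v=(v_j)$ be positive sequences
with $\sum_j\min(u_j,v_j)<\infty$. Denote by $K^q_{u,v}$ the subspace of
constant sequences in the sum
$$\ell_2(u;\ell_2)_{1/q}+\ell_2(v;\ell_2)_{1/q'}$$
of two weighted $\ell_2$-valued spaces. It is homogeneous and
Hilbertian, and it is a quotient of a subspace of $C_q\oplus R_q$. We
use the following known results.

\begin{enumerate}[(A)]
\item Every $F\in HQS(C\oplus R)$ is completely isomorphic to
$\lambda C\cap\gamma R\cap K^\infty_{u,v}$ for some
$\lambda,\gamma\ge0$ and some $u,v$ \cite[Theorem~2.3]{jx}.
\item Two regular spaces in $HQS(C\oplus R)$ with equivalent fundamental
functions are completely isomorphic \cite[Theorems~0.1 and 3.8]{jx}.
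\item $C_q$ and $R_q$ are quotients of subspaces of $C\oplus R$
\cite{xu}.
\item $C_q$ and $R_q$ are $\OUMD_p$ for $1<p,q<\infty$ (\cite{musat};
see the appendix of \cite{qiu}). The property $\OUMD_p$ passes to
subspaces, quotients and finite direct sums, because
$L_p(\mathcal M;\,\cdot\,)$ respects these operations \cite{pis-ast}.
\end{enumerate}

\begin{lem}\label{sandwich}
Let $F=\lambda C_q\cap\gamma R_q\cap K^q_{u,v}$ and
$$\psi(a,b)=\lambda^2a+\gamma^2b+\sum_j\min(au_j,bv_j),\qquad a,b>0 .$$
The identity maps
$$a^{-1/2}C_q\cap b^{-1/2}R_q\longrightarrow F\longrightarrow
a^{-1/2}C_q+b^{-1/2}R_q$$
have cb norms $\lesssim\psi(a,b)^{1/2}$ and $\lesssim\psi(a,b)^{-1/2}$,
respectively. Moreover,
$$\Phi_c(n)\sim\psi(n^{1/q'},n^{1/q}),\qquad\Phi_r(n)\sim\psi(n^{1/q},n^{1/q'}).$$
\end{lem}

\pf For the first map, only the factor $K^q_{u,v}$ needs comment. Split
a constant sequence into its parts on $\{j:au_j\le bv_j\}$ and on the
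complement, and use (P1).

For the second map, one of the three terms of $\psi$ is at least
$\psi/3$. If it is the first or the second, the estimate is immediate.
Otherwise let $w_j=\min(au_j,bv_j)$ and $w=\sum_jw_j$. The map
$(x_j)\mapsto w^{-1}\sum_jw_jx_j$ is the identity on constant sequences.
By Cauchy--Schwarz and (P1), it has cb norm at most $w^{-1/2}$ from
$\ell_2(u;\ell_2)_{1/q}$ to $a^{-1/2}C_q$, and also from
$\ell_2(v;\ell_2)_{1/q'}$ to $b^{-1/2}R_q$.

By (P2), $\sum_{k\le n}e_{1k}\ot e_k$ is the $n\times n$ identity matrix
in $R\ot_{\min}C_q=S_{2q}$ and in $R\ot_{\min}R_q=S_{2q'}$. Take
$a=n^{1/q}$ and $b=n^{1/q'}$. The norm of this element over the
intersection above is $\lesssim1$. Its norm over the sum is $\gtrsim1$,
as one sees by applying the normalized trace to a decomposition. This
gives $\Phi_r$, and $\Phi_c$ is symmetric. \cqd

Now let $F$ be as in (A), so that $q=\infty$, and put
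$\phi(x)=\psi(1,x)$. The function $\phi$ is continuous and
nondecreasing, and $\phi(x)/x$ is nonincreasing. We have
$\Phi_r(n)\sim\phi(n)$ and $\Phi_c(n)\sim n\phi(1/n)$. Hence $F$ is
regular if and only if there is $0<\varepsilon\le1/2$ such that
\begin{equation}\label{index}
M^\varepsilon\lesssim\frac{\phi(Mx)}{\phi(x)}\lesssim M^{1-\varepsilon},
\qquad x>0,\ M\ge1 .
\end{equation}

\begin{lem}\label{embed}
Let $1<p<\infty$ and $n\ge1$, and let $x>0$ be rational. Then $C^n$ and
$R^n$ embed completely into $S_p[F]$ with distortions at most
$$c\,\Big(\frac{\phi(nx)}{\phi(x/n)}\Big)^{1/2}\qquad\text{and}\qquad
c\,\Big(\frac{n^2\phi(x/n)}{\phi(nx)}\Big)^{1/2},$$
respectively, where $c$ is a universal constant.
\end{lem}

\pf Write $x=m/k$ with integers $k,m\ge1$. View
$\ell_2^k\ot\ell_2^n\ot\ell_2^m$ as a subspace of $\ell_2$. For
$h\in\ell_2^n$ put
$$Jh=\sum_{i\le k}\sum_{l\le m}e_i\ot(e_i\ot h\ot e_l)\ot e_l
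\in C_p\ot\ell_2\ot R_p .$$
Thus $J$ tensors $h$ with an identity matrix on each side. Let $P$ be
the left inverse of $J$ obtained by projecting onto the relevant
coordinates and applying the two normalized traces. In any Schatten
class, the normalized trace has norm equal to the inverse of the norm of
the identity. So (P2) and (P5) give, with $\nu=(km)^{1/2p}$,
\begin{align*}
\|J:C^n\to S_p[C]\|_{cb}&=\|P:S_p[C]\to C^n\|_{cb}^{-1}=\nu\sqrt k,\\
\|J:R^n\to S_p[R]\|_{cb}&=\|P:S_p[R]\to R^n\|_{cb}^{-1}=\nu\sqrt m .
\end{align*}
The identity between $C^n$ and $R^n$ has cb norm $\sqrt n$ in both
directions. It follows that the maps
$$J:C^n\to S_p\big[k^{-1/2}C\cap(mn)^{-1/2}R\big],\qquad
P:S_p\big[k^{-1/2}C+(m/n)^{-1/2}R\big]\to C^n$$
have cb norms $\lesssim\nu$ and $\lesssim\nu^{-1}$. By
Lemma~\ref{sandwich},
$$\|J:C^n\to S_p[F]\|^2_{cb}\,\|P:S_p[F]\to C^n\|_{cb}^2
\lesssim\frac{\psi(k,mn)}{\psi(k,m/n)}=\frac{\phi(nx)}{\phi(x/n)}.$$
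For $R^n$ the same argument gives the bound
$\psi(kn,m)/\psi(k/n,m)=n^2\phi(x/n)/\phi(nx)$. \cqd

\noindent{\it Proof of Theorem~\ref{reg}.}
The implication (i)$\Rightarrow$(ii) was noted in the introduction, and
(iv)$\Rightarrow$(i) is (D). For the other two we take $F$ as in (A).

(ii)$\Rightarrow$(iii). A complete embedding of $C^n$ into $S_p[F]$
induces an embedding of $S_p[C^n]$ into $S_p[S_p[F]]=S_p[F]$ with the
same distortion. The same holds for $R^n$. By Theorem~\ref{ruan}, the
UMD constants of $S_p[C^n]$ and $S_p[R^n]$ tend to infinity. So
Lemma~\ref{embed} provides an $n\ge2$ such that
$$2\le\frac{\phi(nx)}{\phi(x/n)}\le\frac{n^2}2$$
for all rational $x>0$, and then for all $x>0$. Iterating these
inequalities gives \eqref{index}.

(iii)$\Rightarrow$(iv). With $\varepsilon$ as in \eqref{index}, choose
$1/\varepsilon<q<\infty$. For $j\in\mathbb Z$ put
$\tilde u_j=2^{-j/q}\phi(2^j)$ and $\tilde v_j=2^{-j/q'}\phi(2^j)$. For
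$x>0$,
$$\sum_j\min\big(x^{1/q}\tilde u_j,\,x^{1/q'}\tilde v_j\big)
=\sum_j\phi(2^j)\min\big((2^{-j}x)^{1/q},(2^{-j}x)^{1/q'}\big)\sim\phi(x),$$
since by \eqref{index} the terms decay geometrically on both sides of
$2^j=x$. Let $E=K^q_{\tilde u,\tilde v}$. By (C), $E$ belongs to
$HQS(C\oplus R)$. Take $x=n$ and $x=1/n$ above. By
Lemma~\ref{sandwich}, the row and column fundamental functions of $E$
are equivalent to $\phi(n)$ and $n\phi(1/n)$. These are equivalent to
the fundamental functions of $F$. By (B), $F$ is completely isomorphic
to $E$. \cqd

\section{Examples}

\noindent{\it Proof of Corollary~\ref{schatten}.}
Since $S_q=C_q\ot_hR_q$, the space $S_p[S_q]$ corresponds to
$\theta=(1/p,1/q,1/q',1/p')$. Condition \eqref{crit} reads
$$2\Big|\frac1p-\frac1q\Big|+\Big|\frac1q-\frac1{q'}\Big|<1,$$
which is \eqref{range}. If it fails, $S_p[S_q]$ is not UMD, so $S_q$ is
not $\OUMD_p$. If it holds, then $(1/q,1/p)$ is interior to the convex
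hull of $(0,0)$, $(1,1)$, $(\frac12,0)$ and $(\frac12,1)$. In this range
$S_q$ is $\OUMD_p$ by Musat's interpolation theorem, whose proof is
reproduced in the appendix of \cite{qiu}. \cqd

In particular, $S_2$ is the only Schatten class that is $\OUMD_p$ for
all $1<p<\infty$. The same computation applies to longer iterations.

\begin{cor}
Let $1\le p_1,\dots,p_n\le\infty$. The Banach space
$S_{p_1}[S_{p_2}[\cdots[S_{p_n}]\cdots]]$ is UMD if and only if
$$2\sum_{k=1}^{n-1}\Big|\frac1{p_k}-\frac1{p_{k+1}}\Big|+\Big|1-\frac2{p_n}\Big|<1 .$$
\end{cor}

\pf Apply Theorem~\ref{main} to the exponents
$p_1,\dots,p_n,p_n',\dots,p_1'$. \cqd

We end with the standard Hilbertian examples.

\begin{cor}
Let $1<p<\infty$ and $1\le q\le\infty$. Each of the spaces $C_q$,
$C_q\cap R_q$ and $C_q+R_q$ is $\OUMD_p$ if and only if $1<q<\infty$.
\end{cor}

\pf For $1<q<\infty$ use (D). For $q\in\{1,\infty\}$ the spaces are $C$,
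$R$, $C\cap R$ and $C+R$. Each of their fundamental functions is
equivalent to $1$ or to $n$. So they are not regular, and
Theorem~\ref{reg} applies. \cqd

\end{document}
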